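\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=23mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\L{\mathcal{L}}
\def\d{\mathrm{d}}
\def\e{\mathrm{e}}
\def\i{\mathrm{i}}
\def\eps{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Arbitrary eddy closures and well-posedness of 3D Euler equations\\ by L\'evy transport-stretching noises}
\author{Claude}
\date{Autonomous unpublished manuscript}
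\maketitle

\begin{abstract}
We study the 3D Euler equations on the torus with a pure jump L\'evy noise which transports and stretches the vorticity in the Marcus sense. We prove that small-scale noise of this kind can generate any limit dynamics. Every autonomous equation which fixes the origin and is the limit of bounded Galerkin truncations is also the limit of the stochastic Euler equations, along state-independent noises whose total variation tends to zero. Examples include the Navier--Stokes equations, hyperviscosity of any order and the nonlinear Smagorinsky model. The same noises make the Euler equations unconditionally well posed: each $L^2$ datum has exactly one adapted weak solution of finite energy, and almost surely this solution is global and analytic in space at almost every time.
\end{abstract}

\section{Introduction}

The subject of this paper is the Euler system on the torus $\T^3$ in which a L\'evy noise both transports and stretches the vorticity:
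\begin{equation}\label{euler}
\d\xi+(u\cdot\nabla\xi-\xi\cdot\nabla u)\,\d t+\diamond\,(\d L\cdot\nabla\xi-\xi\cdot\nabla\,\d L)=0,\qquad u|_{t=0}=u_0 .
\end{equation}
Here $u$ is the mean zero velocity field with $\curl u=\xi$, and $L$ is a pure jump L\'evy process of divergence free vector fields. The symbol $\diamond$ refers to the Marcus rule \cite{KPP}: when $L$ jumps by $\sigma$, the vorticity is pushed forward by the time-one flow of $\sigma$. Equation \eqref{euler} is the jump version of stochastic advection by Lie transport \cite{Holm,CFH}, and the 3D counterpart of the model of Luo and Teng \cite{LT}. The noise acts linearly, and each jump conserves the helicity and the circulation around advected contractible loops.

We ask which deterministic equations can be limits of \eqref{euler} when the noise moves to small scales. The answer is that essentially all autonomous equations can, whether their closure term is linear or not. We also show that the noises used for this purpose give global existence and uniqueness of weak solutions to \eqref{euler}, for all data of finite energy and with probability one.

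\subsection{Motivations}

Galeati \cite{Gal} discovered that Brownian transport noise of vanishing spatial scale turns a transport equation into the heat equation. Flandoli, Galeati and Luo \cite{FGL} derived the 2D Navier--Stokes equations from stochastic 2D Euler equations in the same way, which gives a rigorous form of Boussinesq's eddy viscosity hypothesis. For jump noise, Flandoli, Papini and Rehmeier \cite{FPR} found a nonlocal operator in the equation for the mean; see \cite{CFM} for numerical results. Luo and Teng \cite{LT} proved convergence of the solutions themselves. They obtained the Laplacian again, and suggested that the special form of their noise may be the reason. A nonlinear eddy viscosity of Smagorinsky type was derived in 2D in \cite{FLL}, from a noise that depends nonlinearly on the solution. These works leave open which closures a linear transport noise can produce.

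In three dimensions there is a prior difficulty, since the Euler equations are not well posed. Smooth solutions can blow up \cite{ABC}, and weak solutions of finite energy are not unique \cite{DS,Wie}. Hofmanov\'a, Lange and Pappalettera \cite{HLP} showed that non-uniqueness survives smooth Brownian transport noise.

The positive results for noises of transport type concern strong solutions. Flandoli and Luo \cite{FL} prevented blow-up in the 3D Navier--Stokes equations by a noise that transports the vorticity without stretching it, and explained why stretching obstructs their argument. Agresti \cite{Ag} treated the Navier--Stokes equations with transport of the velocity. Agresti, Butori and Luongo \cite{ABL} included stretching, assuming a logarithmic hyperviscosity. Jiao and Romito \cite{JR} inserted fractional derivatives into the noise; they obtained fractional dissipation in the limit and delayed blow-up for the Euler equations. In each of these theorems the noise is fitted to a bounded set of data, and the conclusion has probability $1-\eps$. For the Euler equations, global smooth solutions with probability one were obtained in \cite{BMX,Bag} by superlinear noises which are not of transport type. We know of no earlier result in which a linear noise restores uniqueness of finite energy weak solutions to the 3D Euler equations.

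Our approach uses the stretching term as the source of dissipation. Foliate the torus by surfaces and slide each leaf along itself. Suppose that, as one crosses the leaves, the displacement runs about $\omega$ times around a closed loop of diameter $a\ll1$. Particles move by $O(a)$. The velocity, however, gains a normal component of size $\omega$ times its circulation around the loop, and the rest of the change is a gradient up to $O(a)$. With a suitable loop and a large $\omega$, the jump is therefore close to the identity plus a differential operator of any prescribed order. The approximation holds \emph{strongly} in $L^2$. If the leaves are curved, the average of this operator over translations can be dissipative.

The lowest order case of this mechanism is the $\alpha$-effect of dynamo theory \cite{Mof}, which Butori and Luongo \cite{BL} derived from a Brownian scaling limit. Selecting one iterated integral by resonant frequencies is a device from control theory \cite{KJ,SL}. To get nonlinear closures we let the Euler nonlinearity multiply signals stored in high modes. This is related in spirit to the controllability method of Agrachev and Sarychev \cite{AS}, and to the realization of finite dimensional vector fields in PDEs \cite{Pol,Tao}.

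We use the following notation. The torus $\T^3=(\R/2\pi\Z)^3$ carries the normalized Lebesgue measure, and $\|\cdot\|$, $\<\cdot,\cdot\>$ refer to $L^2$. Let $H$ be the space of divergence free $L^2$ fields of mean zero, and $\Pi$ the orthogonal projection onto $H$. For an integer $K\ge1$, let $H_K\subset H$ consist of the fields with frequencies $|k|_\infty\le K$. Let $P_K$ be the orthogonal projection onto $H_K$, and put $P_K^\perp=\Id-P_K$ on $H$. We write $B(u)=\Pi(u\cdot\nabla u)$; for $u\in H$ and smooth $\phi\in H$ this means $\<B(u),\phi\>=-\<u,u\cdot\nabla\phi\>$. Finally, $\tau_yu=u(\cdot+y)$, $\partial_v=v\cdot\nabla$, and $m(D)$ is the Fourier multiplier with symbol $m(k)$.

\subsection{Structure of noise}

Let $\mathcal X$ be the space of smooth divergence free fields on $\T^3$, and let $\varphi^\sigma_t$ be the flow of $\sigma\in\mathcal X$. In terms of the velocity, the noise operator in \eqref{euler} is $\L_\sigma u=\Pi(\curl u\times\sigma)$. The Marcus map and its increment are
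\begin{equation}\label{marcus}
\e^{-\L_\sigma}u=\Pi\big[(D\varphi^\sigma_{-1})^{\top}\,u\circ\varphi^\sigma_{-1}\big],\qquad J_\sigma=\e^{-\L_\sigma}-\Id .
\end{equation}
Both are bounded operators on $H$.

A measure $\mu$ on $\mathcal X\setminus\{0\}$ is called \emph{admissible} if
\begin{equation}\label{adm}
\var(\mu):=\int\|\sigma\|_{L^\infty}\,\mu(\d\sigma)<\infty,\qquad
\sup_{\|u\|\le1}\int\big(\|P_nJ_\sigma u\|+\|P_nJ_\sigma u\|^2\big)\,\mu(\d\sigma)<\infty\quad\forall n .
\end{equation}
It is \emph{symmetric} if it is invariant under $\sigma\mapsto-\sigma$, and \emph{homogeneous} if it is invariant under all $\tau_y$. Take a filtered probability space satisfying the usual conditions. Let $N$ be an $(\mathcal F_t)$-Poisson random measure with intensity $\mu(\d\sigma)\,\d s$, and $\tilde N$ the compensated measure. Our noise is
\[
L_t=\int_0^t\!\!\int\sigma\,N(\d\sigma,\d s).
\]
It is a L\'evy process of continuous vector fields with smooth jumps, and $\E\sum_{s\le1}\|\Delta L_s\|_{L^\infty}=\var(\mu)$. Thus $\var(\mu)$ bounds the mean distance by which the noise moves a particle in unit time.

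\subsection{Main results}

We state the well-posedness result first, because it gives a meaning to the solutions appearing in the scaling limit.

\subsubsection{Well-posedness of stochastic 3D Euler equations}

\begin{definition}\label{def-sol}
Let $\mu$ be admissible and $u_0\in H$. A weak solution of \eqref{euler} is an adapted process $u:[0,\infty)\to H$, with paths that are c\`adl\`ag for the weak topology, such that for every $\phi\in\bigcup_nH_n$, $\P$-a.s. for all $t\ge0$,
\begin{equation}\label{weak}
\<u(t),\phi\>=\<u_0,\phi\>+\int_0^t\<u(s),u(s)\cdot\nabla\phi\>\,\d s+\sum_{s\le t}\<J_{\Delta L_s}u(s-),\phi\>.
\end{equation}
\end{definition}

Weakly c\`adl\`ag paths are locally bounded in $H$. By \eqref{adm} and the compensation formula, the sum in \eqref{weak} therefore converges absolutely, and no counterterm is needed. The definition asks for no energy inequality, no moment bound and no spatial regularity.

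\begin{definition}\label{def-reg}
An admissible measure is \emph{regularizing} if the following hold on every stochastic basis, for all $u_0\in H$ and $T>0$.
\begin{enumerate}
\item[\rm(1)] A weak solution $u$ exists, and any two weak solutions are indistinguishable.
\item[\rm(2)] Almost surely, $u$ is c\`adl\`ag in the norm of $H$ and $\int_0^T\sum_k\e^{|k|_\infty^2}|\hat u_k(t)|^2\,\d t<\infty$.
\item[\rm(3)] For convergence in probability in $L^\infty(0,T;H)$, the solution depends continuously on $u_0$ and is the limit of its Galerkin approximations.
\end{enumerate}
\end{definition}

By (2), $u(t)$ is real analytic for almost every $t$. Interpolation also gives $u\in L^p(0,T;C^m(\T^3))$ almost surely, for all finite $p$ and $m$.

\begin{theorem}\label{thm-wp}
For every $\delta>0$ there is a symmetric, homogeneous, regularizing measure $\mu$ with $\var(\mu)\le\delta$.
\end{theorem}

\subsubsection{Scaling limits}

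The next theorem is the principal result of the paper.

\begin{theorem}\label{thm-univ}
For each $n\ge1$, let $F_n:H_n\to H_n$ be any locally Lipschitz map with $F_n(0)=0$. Then there are regularizing measures $\mu^n$, with $\var(\mu^n)\to0$, which have the following property. Let $u_0\in H$ and $T>0$ be such that the solutions of
\[
\partial_tv^n=F_n(v^n),\qquad v^n(0)=P_nu_0,
\]
exist on $[0,T]$ and are bounded in $C([0,T];H)$ uniformly in $n$. Let $u^n$ be the weak solution of \eqref{euler} with datum $u_0$ and L\'evy measure $\mu^n$. Then
\[
\sup_{t\le T}\|u^n(t)-v^n(t)\|\to0\quad\text{in probability}.
\]
\end{theorem}

The measures do not depend on $u_0$ or $T$. The condition $F_n(0)=0$ reflects the fact that $u\equiv0$ solves \eqref{euler} for every noise.

\begin{corollary}\label{cor}
Let $\kappa,\alpha,c>0$. For each item below there are regularizing measures $\mu^n$ with $\var(\mu^n)\to0$ such that the stated convergence holds in probability, for all $u_0\in H$ and $T>0$.
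\begin{enumerate}
\item[\rm(a)] The distance in $L^2(0,T;H)$ from $u^n$ to the set of Leray--Hopf solutions of
\[
\partial_tv+B(v)=-\kappa(-\Delta)^\alpha v,\qquad v(0)=u_0,
\]
tends to zero. For $\alpha=1$ these are the 3D Navier--Stokes equations.
\item[\rm(b)] $u^n$ converges in $L^2(0,T;H)$ to the unique weak solution of the Smagorinsky model
\[
\partial_tv+B(v)=\Pi\operatorname{div}\big((\kappa+c|\nabla^sv|)\nabla^sv\big),\qquad v(0)=u_0,
\]
where $\nabla^s$ is the symmetric gradient.
\item[\rm(c)] $u^n\to v$ in $L^\infty(0,T;H)$ whenever the deterministic Euler equations have a solution $v$ with datum $u_0$ that is continuous from $[0,T]$ to $H^3(\T^3)$.
\item[\rm(d)] $u^n$ converges in $L^\infty(0,T;H)$ to the constant path $u_0$.
\end{enumerate}
\end{corollary}

\begin{remark}\rm
These effects come entirely from stretching. If a scalar $f$ is transported by the same noise, the jumps of $\<f,\phi\>$ in unit time have total mean size at most $\var(\mu)\|f_0\|\,\|\nabla\phi\|_{L^\infty}$. So a sequence with $\var(\mu^n)\to0$ has no effect in the limit on scalars, and the same is true of 2D vorticity.
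\end{remark}

\begin{remark}\rm
The results have the following limitations. The noises are built for the purpose and have widely separated scales. They are continuous in space, but we claim no H\"older regularity. Their mean effect is an operator of infinite order, which is why the test functions in \eqref{weak} are trigonometric polynomials. We do not claim that $u(t)$ is smooth at every time, and the exceptional null set may depend on $u_0$. The method does not cover Brownian noise, whose It\^o--Stratonovich corrector has order two.
\end{remark}

Section \ref{sec-pre} collects facts on Marcus maps and a stochastic Gronwall inequality. The noises are constructed in Section \ref{sec-noise}. Theorem \ref{thm-wp} is proved in Section \ref{sec-wp}, and Theorem \ref{thm-univ} and its corollary in Section \ref{sec-lim}. Two explicit averages are computed in the appendix.

\section{Preliminaries}\label{sec-pre}

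\subsection{Marcus maps}

For a diffeomorphism $\Phi$ of $\T^3$ with $\det D\Phi=1$, put $U_\Phi u=\Pi[(D\Phi)^\top u\circ\Phi]$. Pull-back commutes with the exterior derivative, so
\[
\curl U_\Phi u=(D\Phi)^{-1}(\curl u)\circ\Phi .
\]
This shows that \eqref{marcus} is the Marcus map of \eqref{euler}. Since $\curl$ is injective on $H$, it also gives $U_\Phi U_\Psi=U_{\Psi\circ\Phi}$, and hence
\begin{equation}\label{conj}
U_\Phi J_\sigma U_\Phi^{-1}=J_{\sigma'},\qquad \sigma'=(D\Phi)^{-1}\sigma\circ\Phi\in\mathcal X .
\end{equation}
In particular $\tau_yJ_\sigma\tau_{-y}=J_{\tau_y\sigma}$. A change of variables gives $\<U_\Phi u,\curl\psi\>=\<u,\curl U_{\Phi^{-1}}\psi\>$. Therefore
\begin{equation}\label{dual}
\<J_\sigma u,\curl\psi\>=\<u,\curl J_{-\sigma}\psi\>,\qquad u\in H,\ \psi\in H\cap C^\infty .
\end{equation}

\subsection{A stochastic Gronwall inequality}

Let $x_t=x_0+\int_0^tg\,\d s+\int_0^t\!\int h\,\tilde N(\d\sigma,\d s)$ take values in a Euclidean space, with $h$ predictable and $\int_0^t\!\int\|h\|^2\,\d\mu\,\d s<\infty$ almost surely. It\^o's formula gives
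\begin{equation}\label{ito}
\|x_t\|^2=\|x_0\|^2+\int_0^t\Big(2\<x,g\>+\int\|h\|^2\,\d\mu\Big)\d s+\mathcal M_t .
\end{equation}
Here and below, $\mathcal M$ denotes a local martingale starting from $0$. We call the integrand in \eqref{ito} the \emph{drift} of $\|x\|^2$. The following lemma is standard.

\begin{lemma}\label{gronwall}
Let $X\ge0$ be adapted and c\`adl\`ag. Let $g,h\ge0$ be progressive with locally integrable paths, and let $x\ge0$ be a constant. If $X_t\le x+\int_0^t(gX+h)\,\d s+\mathcal M_t$ for all $t$, then for $\rho>0$ and $b,\eta\ge0$,
\[
\P\Big(\sup_{t\le T}X_t>\rho\Big)\le\frac{\e^b(x+\eta)}{\rho}+\P\Big(\int_0^Tg\,\d s>b\Big)+\P\Big(\int_0^Th\,\d s>\eta\Big).
\]
\end{lemma}

\begin{proof}
Let $Y\ge X$ be the right-hand side of the assumed inequality, and put $Z_t=\e^{-\int_0^tg}\,Y_t$. The product rule gives $0\le Z_t\le x+\int_0^th\,\d s+\mathcal M'_t$ for a local martingale $\mathcal M'$. Let $\tau=\inf\{t:\int_0^th\,\d s>\eta\}$. Then $x+\eta+\mathcal M'_{t\wedge\tau}$ is a nonnegative local martingale which dominates $Z_{t\wedge\tau}$. The maximal inequality for nonnegative supermartingales gives the claim.
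\end{proof}

\section{L\'evy noises with prescribed mean effect}\label{sec-noise}

We first analyze a single jump. We then combine such jumps into compound Poisson noises, and finally superpose infinitely many of these.

\subsection{A single jump}

Fix an integer $r\ge1$ and linearly independent $k_1,k_2\in\Z^3$. Put $k_3=-k_1-k_2$, $e=k_1\times k_2$, and
\[
I(x)=\sum_{j=1}^3\cos(k_j\cdot x),\qquad \nu_\beta=\nabla I+\beta,\qquad W_\beta=e\times\nu_\beta\qquad(\beta\in e^\perp,\ |\beta|\le1).
\]
The fields $e$ and $W_\beta$ are divergence free and orthogonal to $\nu_\beta$. They commute, because $\partial_eI=0$. Define
\begin{equation}\label{G}
G_\beta\psi=-\frac4{3|e|^2}\,\Pi\Big[\nu_\beta\,\partial_{W_\beta}\big(\nu_\beta\cdot\curl\partial_e^{r-1}\psi\big)\Big],\qquad G=G_0 .
\end{equation}
By Lemma \ref{lem-avg},
\begin{equation}\label{avg}
\int_{\T^3}\tau_yG\tau_{-y}\,\d y=\partial_e^r .
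\end{equation}

We use the closed loop
\begin{equation}\label{loop}
X_1(\theta)=\cos2\theta,\qquad X_2(\theta)=\cos\theta+\sin(2r+1)\theta .
\end{equation}
Given $\eta\ne0$ and $0<|a|\le1/4$, set
\[
\omega=\frac{2^{r+2}(r-1)!\,\eta}{3|e|^4\,a^{r+2}},\qquad \Gamma_a=\big\{\ell\in\Z^3\cap e^\perp:\ |\ell|\le|a|^{1/2}|\omega|\big\}.
\]
For $\ell\in\Gamma_a$ put $\beta=\ell/\omega$ and $\Theta(x)=\omega I(x)+\ell\cdot x\pmod{2\pi}$, and define
\[
\sigma_{a,\ell}=-a\big[X_1(\Theta)\,e+X_2(\Theta)\,W_\beta\big].
\]
Since $\nabla\Theta=\omega\nu_\beta$, this field belongs to $\mathcal X$. Clearly $\|\sigma_{a,\ell}\|_{L^\infty}\le C|a|$. If $r$ is even, then $\sigma_{-a,\ell}=-\sigma_{a,\ell}$.

The parameter $\ell$ will be chosen at random. Its role is to keep the small scales of a rough solution from resonating with the jump.

\begin{lemma}\label{lem-jump}
Fix $k_1,k_2,r,\eta$ and a smooth $\psi\in H$. There is a constant $C$ such that, for all $0<|a|\le1/4$ and $u\in H$,
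\begin{gather}
\max_{\ell\in\Gamma_a}\|J_{\sigma_{a,\ell}}\psi-\eta G\psi\|\le C|a|^{1/2},\label{jump1}\\
\frac1{\#\Gamma_a}\sum_{\ell\in\Gamma_a}\big\<u,\curl(J_{\sigma_{a,\ell}}\psi-\eta G\psi)\big\>^2\le C|a|\,\|u\|^2 .\label{jump2}
\end{gather}
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{a,\ell}$ and $W=W_\beta$.

\textbf{Step 1. Removing a gradient.} Put
\[
Y(x,\theta)=\varphi^W_{aX_2(\theta)}(x)+aX_1(\theta)e,\qquad f(x,\theta)=\partial_\theta Y\cdot\psi(Y).
\]
These are smooth functions of $(x,\theta,\beta,a)$ which do not otherwise involve $\omega$. The phase $\Theta$ is constant along the commuting fields $e$ and $W$. Hence $\varphi^\sigma_{-1}(x)=Y(x,\Theta(x))$, and the chain rule gives
\[
(D\varphi^\sigma_{-1})^\top\psi\circ\varphi^\sigma_{-1}=\big[(D_xY)^\top\psi(Y)+\omega f\nu_\beta\big]_{\theta=\Theta(x)} .
\]
Let $\bar f(x)$ be the mean of $f$ in $\theta$. The function $g=\int_0^\theta(f-\bar f)\,\d\theta'$ is periodic in $\theta$. The gradient of $g(x,\Theta(x))$ equals $\nabla_xg+\omega(f-\bar f)\nu_\beta$, and $\Pi$ annihilates it. Therefore
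\begin{equation}\label{step1}
J_\sigma\psi=\Pi[\omega\bar f\nu_\beta]+\Pi[h_1(x,\Theta(x))],\qquad h_1=(D_xY)^\top\psi(Y)-\psi-\nabla_xg .
\end{equation}
The function $h_1$ is smooth in $(x,\theta,\beta,a)$ and vanishes at $a=0$.

\textbf{Step 2. The circulation.} We have $f=aX_1'\,(e\cdot\psi)(Y)+aX_2'\,(W\cdot\psi)(Y)$. For a smooth function $b$, the Taylor series of $b(Y)$ in $a$ is $\sum_{i,j\ge0}a^{i+j}X_1^iX_2^j\,\partial_e^i\partial_W^jb/(i!j!)$. Set
\begin{equation}\label{cij}
c_{ij}=\frac1{2\pi\,i!\,j!}\int_0^{2\pi}X_1^i\,(X_2^j)'\,\d\theta .
\end{equation}
Integrating by parts in $\theta$ in the terms containing $X_1'$, we find that $\bar f$ has the Taylor series
\[
\sum_{i,j\ge1}a^{i+j}c_{ij}\,\partial_e^{i-1}\partial_W^{j-1}\zeta,
\]
where
\[
\zeta=\partial_e(W\cdot\psi)-\partial_W(e\cdot\psi)=(e\times W)\cdot\curl\psi=-|e|^2\,\nu_\beta\cdot\curl\psi .
\]
By Lemma \ref{lem-loop}, the only nonzero coefficient with $i+j\le r+2$ is $c_{r2}=2^{-r}/(r-1)!$. Thus $\bar f-a^{r+2}c_{r2}\partial_e^{r-1}\partial_W\zeta$ is $a^{r+3}$ times a smooth function of $(x,\beta,a)$. Since $\omega a^{r+2}c_{r2}=4\eta/(3|e|^4)$, formula \eqref{step1} becomes
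\begin{equation}\label{step2}
J_\sigma\psi=\eta G_\beta\psi+a\,\Pi\big[h_a(x,\Theta(x),\beta)\big],
\end{equation}
where every derivative of $h_a(x,\theta,\beta)$ is bounded uniformly in $a$. As $|\beta|\le|a|^{1/2}$, we also have $\|G_\beta\psi-G\psi\|_{H^1}\le C|a|^{1/2}$. This proves \eqref{jump1}. For \eqref{jump2}, it remains to treat the last term in \eqref{step2}.

\textbf{Step 3. Averaging in $\ell$.} Multiply $h_a$ by a smooth cut-off in $\beta$ that equals one for $|\beta|\le1/2$ and is supported in $|\beta|<1$. Expand the product in a Fourier series in $(x,\theta,\beta)$. For $|\beta|\le 1/2$ this gives
\[
h_a=\sum_{p,j,q}\hat h_{pjq}\,\e^{\i(p\cdot x+j\theta+q\cdot\beta)},\qquad \sum_{p,j,q}(1+|p|+|j|)\,|\hat h_{pjq}|\le C,
\]
uniformly in $a$. For a constant vector $c$ with $|c|=1$,
\[
\curl\big(c\,\e^{\i(p\cdot x+j\Theta)}\big)=\i\,(p+j\omega\nabla I+j\omega\beta)\times c\;\e^{\i(p\cdot x+j\omega I)}\,\e^{\i j\ell\cdot x}.
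\]
If $j=0$, the pairing of this field with $u$ is at most $|p|\,\|u\|$ in modulus. If $j\ne0$, expand $\beta$ in a basis of $e^\perp$. The pairing is then a sum of three terms $b_\ell\int w\,\e^{\i j\ell\cdot x}\,\d x$, where $|b_\ell|\le1$, the function $w$ does not depend on $\ell$, and $\|w\|\le C(|p|+|j\omega|)\|u\|$. By Bessel's inequality, its root mean square over $\ell\in\Gamma_a$ is at most
\[
C\,\frac{|p|+|j\omega|}{(\#\Gamma_a)^{1/2}}\,\|u\|\le C\,(|p|+|j|)\,|a|^{-1/2}\|u\| .
\]
Here we used $\#\Gamma_a\ge\max\{1,C^{-1}|a|\omega^2\}$, which holds because the lattice $\Z^3\cap e^\perp$ has rank two. Sum over $(p,j,q)$ by Minkowski's inequality and multiply by $|a|$. This gives \eqref{jump2}.
\end{proof}

\subsection{Compound Poisson noises}

A finite measure carried by the translates of finitely many fields in $\mathcal X$ will be called a \emph{block}. The operators $J_\sigma$ are uniformly bounded on such a set of fields. For a block $\mu$ put
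\[
A_\mu u=\int J_\sigma u\,\mu(\d\sigma),\qquad Q_\mu(u)=\int\|J_\sigma u\|^2\,\mu(\d\sigma).
\]
The first kind of block imitates an arbitrary linear operator on finitely many modes.

\begin{proposition}\label{prop-any}
Let $K\ge1$, $\eps>0$, and let $\A:H_K\to H_K$ be linear. There is a block $\mu$ with $\var(\mu)\le\eps$ and
\[
\|A_\mu\psi-\A\psi\|\le\eps\|\psi\|,\qquad Q_\mu(\psi)\le\eps^2\|\psi\|^2,\qquad\psi\in H_K .
\]
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the set of linear operators $S$ on $H\cap C^\infty$ with the following property: for every $\eta\neq0$ there are $\sigma_j\in\mathcal X$ such that $\|\sigma_j\|_{L^\infty}\to0$ and $J_{\sigma_j}\psi\to\eta S\psi$ in $H$ for all smooth $\psi\in H$. By \eqref{jump1}, $\mathcal G$ contains the operators $G$ in \eqref{G}. It is stable under scalar multiplication. By \eqref{conj}, it is stable under conjugation by any $U_\Phi$. Let $\mathcal S$ be the closure, in the space of linear maps $H_K\to H$, of the restrictions of elements of $\operatorname{span}\mathcal G$.

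\textbf{Step 1. It suffices to show $\A\in\mathcal S$.} Suppose $S_1,\dots,S_q\in\mathcal G$ and $\|(\sum_i S_i-\A)\psi\|\le\frac\eps2\|\psi\|$ on $H_K$. Choose $\lambda$ so large that $\lambda^{-1}\sum_i\|S_i\psi\|^2\le\frac12\eps^2\|\psi\|^2$ on $H_K$. Let $(\sigma_{i,j})_j$ be the sequence for $S_i$ and $\eta=1/\lambda$. Then $\mu=\lambda\sum_i\delta_{\sigma_{i,j}}$ has the required properties for large $j$.

\textbf{Step 2. Multipliers and commutators.} The coefficients in \eqref{G} are trigonometric polynomials. So the integral in \eqref{avg} equals the average over a sufficiently fine finite subgroup of $\T^3$, and $\partial_e^r\in\operatorname{span}\mathcal G$. The vector $e$ can point in any rational direction, and the polynomials $(e\cdot k)^r$ then span all homogeneous polynomials of degree $r$ in $k$. Hence the complex span of $\mathcal G$ contains $m(D)$ for every complex polynomial $m$ with $m(0)=0$. The values of $m$ on a finite subset of $\Z^3\setminus\{0\}$ can be prescribed freely.

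Conjugate an element of $\operatorname{span}\mathcal G$ with constant coefficients successively by $\e^{-t_i\L_{w_i}}$, $i=1,2,3$, and take the mixed derivative in $t_1,t_2,t_3$ at $0$. The result is a limit of difference quotients, so its restriction lies in $\mathcal S$. By multilinearity, the complexification $\mathcal S_{\mathbb C}$ contains the restriction to $H_K$ of
\begin{equation}\label{comm}
\big[\L_{w_3},[\L_{w_2},[m(D),\L_{w_1}]]\big]
\end{equation}
for all such $m$ and all complex plane waves $w_i=b_i\e^{\i l_i\cdot x}$ with $b_i\cdot l_i=0$.

\textbf{Step 3. Matrix units.} Fix nonzero $k,k'\in\Z^3$ with $|k|_\infty,|k'|_\infty\le K$. Take $p,p'\in\Z^3$ such that
\[
|p|_\infty>3K,\quad |p'|_\infty>2|p|_\infty+2K,\quad (p\times k)\cdot p'\ne0,\quad p'\times k'\ne0 .
\]
Any large $p$ not parallel to $k$ can be completed by such a $p'$. Put $l_1=p-k$, $l_2=p'-p$ and $l_3=k'-p'$. Let $m$ be $1$ at $p$, and $0$ at all other frequencies that occur when \eqref{comm} acts on $H_K$.

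Expand \eqref{comm} into eight products. If the factors to the right of $m(D)$ have indices in $\Sigma\subset\{1,2,3\}$, the product sees only the input frequency $p-\sum_{i\in\Sigma}l_i$. These eight frequencies are
\[
k,\quad p,\quad 2p-p',\quad p+p'-k',\quad k+p-p',\quad k+p'-k',\quad 2p-k',\quad p+k-k' .
\]
Only the first belongs to the spectrum of $H_K$. So on $H_K$ the operator \eqref{comm} equals $\L_{w_3}\L_{w_2}m(D)\L_{w_1}$. It sends frequency $k$ to $k'$ and annihilates the other frequencies.

Let the input have vorticity $\zeta\e^{\i k\cdot x}$, and choose $b_1=p\times k$. After $\L_{w_1}$, the vorticity amplitude is
\[
\i\,p\times(\zeta\times b_1)=-\i\,(p\cdot\zeta)\,p\times k .
\]
For the other two factors we use the following fact. If $\zeta_0\cdot q=0$ and $\zeta_0\cdot q'\ne0$, then the map sending $b\in(q'-q)^\perp$ to the projection of $\zeta_0\times b$ on $q'^\perp$ is bijective. Indeed, if $\zeta_0\times b=cq'$, the scalar product with $\zeta_0$ gives $c=0$. Then $b$ is parallel to $\zeta_0$, and $\zeta_0\cdot(q'-q)\ne0$ forces $b=0$.

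Apply this with $(\zeta_0,q,q')=(p\times k,p,p')$. By the choice of $b_2$ we can produce any vorticity amplitude $\zeta'\perp p'$, and we choose one with $\zeta'\cdot k'\ne0$. Apply it again with $(\zeta',p',k')$. By the choice of $b_3$ we can produce any velocity amplitude $\phi\perp k'$. Thus $\mathcal S_{\mathbb C}$ contains the operator with output $(p\cdot\zeta)\,\phi\,\e^{\i k'\cdot x}$. As $p$ varies, the functionals $\zeta\mapsto p\cdot\zeta$ span the dual of $k^\perp$. Hence these operators span all endomorphisms of the complexification of $H_K$. Taking real parts gives $\A\in\mathcal S$.
\end{proof}

The second kind of block damps a single shell of frequencies. It comes with estimates that hold for all $u\in H$.

\begin{proposition}\label{prop-shell}
Let $n\ge2$ and $\Lambda,\eps>0$. Put $\gamma_n(k)=\Lambda\,\#\{i:|k_i|=n\}$ if $|k|_\infty=n$, and $\gamma_n(k)=0$ otherwise. There is a symmetric homogeneous block $\mu$ with $\var(\mu)\le\eps$ such that, for $\psi\in H_n$ and $u\in H$,
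\begin{align}
\|A_\mu\psi+\gamma_n(D)\psi\|&\le\eps\|\psi\|, & Q_\mu(\psi)&\le\eps^2\|\psi\|^2,\label{shell1}\\
\int\|P_{n-1}J_\sigma u\|\,\d\mu&\le\eps\|u\|, & \int\|P_nJ_\sigma u\|^2\,\d\mu&\le\eps^2\|u\|^2 .\label{shell2}
\end{align}
\end{proposition}

\begin{proof}
We shall choose an even $r$, then $\lambda>0$, and then $a>0$. Put $b=-(-1)^{r/2}\Lambda n^{-r}$ and $\eta=b/\lambda$. For $i=1,2,3$, let $G^i$ and $\sigma^i_{a,\ell}$ be the objects of the previous subsection, built from two coordinate vectors so that $e$ is the $i$-th coordinate vector. Since $G^i$ is a fixed second order operator composed with $\partial_i^{r-1}$, there is an absolute constant $C_0$ with
\[
\|\tau_yG^i\tau_{-y}\psi\|_{H^1}\le C_0\,m^{r+2}\|\psi\|,\qquad\psi\in H_m .
\]
Let $\mu$ be $\lambda$ times the sum over $i$ of the laws of $\pm\tau_y\sigma^i_{a,\ell}$, where the sign, $y\in\T^3$ and $\ell\in\Gamma_a$ are independent and uniform. This block is symmetric and homogeneous.

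Since $r$ is even, Lemma \ref{lem-jump} applies to both signs. Its constant is uniform on the unit ball of $H_n$, which is finite dimensional and invariant under translations. Using also \eqref{dual} and \eqref{avg}, we get $\var(\mu)=O(a)$ and, for $\|u\|,\|\psi\|\le1$,
\begin{align*}
\Big\|A_\mu\psi-b\sum_i\partial_i^r\psi\Big\|&=O(a^{1/2}), &&\psi\in H_n,\\
Q_\mu(\psi)+\int\<J_\sigma u,\curl\psi\>^2\,\d\mu&\le C_1\lambda^{-1}b^2n^{2r+4}+O(a), &&\psi\in H_n,\\
\int|\<J_\sigma u,\curl\psi\>|\,\d\mu&\le C_1|b|(n-1)^{r+2}+O(a^{1/2}), &&\psi\in H_{n-1}.
\end{align*}
Here $C_1$ is absolute, and the implied constants depend on $n,\Lambda,r,\lambda$.

As $r\to\infty$, the symbol $-\Lambda\sum_i(k_i/n)^r$ of $b\sum_i\partial_i^r$ tends to $-\gamma_n(k)$ for $|k|_\infty\le n$. Also $|b|(n-1)^{r+2}\to0$. So all the errors become as small as we wish if we take $r$ large, then $\lambda$ large, and then $a$ small. This gives \eqref{shell1}. Every unit vector of $H_m$ is the curl of some $\psi\in H_m$ with $\|\psi\|\le1$. Summing over orthonormal bases of $H_{n-1}$ and $H_n$ therefore gives \eqref{shell2}.
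\end{proof}

\subsection{Superposition of the blocks}\label{subs-super}

Fix $K\ge1$, a linear map $\A:H_K\to H_K$ and $\delta\in(0,1/4]$. Put $\eps_j=2^{-j-2}\delta$ for $j\ge K$. Let $\mu_K$ be the block of Proposition \ref{prop-any} with $\eps=\eps_K$; if $\A=0$, take $\mu_K=0$. Suppose that $\mu_K,\dots,\mu_{n-1}$ have been chosen. With $\|J_\sigma\|$ denoting the operator norm, set
\begin{gather}
C_j=\int\|J_\sigma\|\,\d\mu_j+\Big(\int\|J_\sigma\|^2\,\d\mu_j\Big)^{1/2},\notag\\
M_{n-1}=1+\sum_{j=K}^{n-1}C_j,\qquad \Lambda_n=\eps_{n-1}^{-2}\,\e^{n^2}M_{n-1}^4 .\label{Lambda}
\end{gather}
Let $\mu_n$ and $\gamma_n$ be given by Proposition \ref{prop-shell} with parameters $(n,\Lambda_n,\eps_n)$. Each block thus damps its shell much faster than the earlier blocks can excite it. Define
\[
\mu=\mu(K,\A,\delta)=\sum_{j\ge K}\mu_j,\qquad \gamma=\sum_{j>K}\gamma_j,\qquad \|u\|_V^2=\sum_k(1+\gamma(k))|\hat u_k|^2,
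\]
and $V=\{u\in H:\|u\|_V<\infty\}$. The sequence $\Lambda_n$ is increasing, so
\begin{equation}\label{V}
\|P_n^\perp u\|\le\Lambda_{n+1}^{-1/2}\|u\|_V\quad(n\ge K),\qquad
\|\nabla u\|_{L^\infty}^2+\sum_k\e^{|k|_\infty^2}|\hat u_k|^2\le C(K)\|u\|_V^2 .
\end{equation}

\begin{proposition}\label{prop-mu}
The measure $\mu$ is admissible and $\var(\mu)\le\delta$. It is symmetric and homogeneous if $\A=0$. For $n\ge K$, define $E_n:H\to H_n$ by
\[
\int P_nJ_\sigma u\,\d\mu=\A P_Ku-\gamma(D)P_nu+E_nu .
\]
Then
\begin{align}
\|E_nu\|&\le\delta\|u\|_V, & \int\|J_\sigma u\|^2\,\d\mu&\le\delta^2\|u\|_V^2 &&(u\in V,\ n\ge K),\label{mu1}\\
\|E_nu\|&\le M_{n-1}\|u\|, & \int\|P_nJ_\sigma u\|^2\,\d\mu&\le M_{n-1}^2\|u\|^2 &&(u\in H,\ n>K).\label{mu2}
\end{align}
Moreover, there are numbers $\theta_n\le\delta^2$ with $\theta_n\to0$ such that
\begin{equation}\label{mu3}
\int\|P_n^\perp J_\sigma u\|^2\,\d\mu\le\theta_n\|u\|_V^2,\qquad u\in V .
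\end{equation}
\end{proposition}

\begin{proof}
The statements on $\var(\mu)$, symmetry and homogeneity are clear. By \eqref{shell2},
\[
\int\|P_nJ_\sigma u\|\,\d\mu\le\Big(\sum_{j\le n}C_j+\sum_{j>n}\eps_j\Big)\|u\|,\qquad n\ge K,
\]
so $E_n$ is well defined. Admissibility will follow from this bound and \eqref{mu2}.

Put $Y_K=A_{\mu_K}-\A P_K$ and $Y_j=A_{\mu_j}+\gamma_j(D)$ for $j>K$. Then $E_n=\sum_jP_nY_j$. Splitting $u=P_ju+P_j^\perp u$ gives
\begin{equation}\label{Yj}
\max\big\{\|Y_ju\|,\ Q_{\mu_j}(u)^{1/2}\big\}\le\eps_j\|u\|+C_j\|P_j^\perp u\| .
\end{equation}
By \eqref{Lambda} and \eqref{V}, the right-hand side is at most $2\eps_j\|u\|_V$. Summing over $j$ proves \eqref{mu1}.

For \eqref{mu2}, we use \eqref{Yj} when $j<n$. When $j\ge n$, the operator $Y_j$ commutes with translations, hence with $P_j$. Thus $\|P_nY_ju\|\le\|Y_jP_ju\|\le\eps_j\|u\|$. Also $\int\|P_nJ_\sigma u\|^2\,\d\mu_j\le\eps_j^2\|u\|^2$ by \eqref{shell2}. Since $\sum_j\eps_j+\sum_{j<n}C_j\le M_{n-1}$, both bounds follow.

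Finally, the embedding $V\subset H$ is compact, so $\|P_n^\perp J_\sigma\|_{V\to H}\to0$ for each $\sigma$. By dominated convergence, the contribution of each fixed block to the best constant in \eqref{mu3} tends to zero. It is also at most $4\eps_j^2$ for all $n$. This proves \eqref{mu3}.
\end{proof}

\section{Well-posedness of stochastic 3D Euler equations}\label{sec-wp}

In this section we prove the following statement. Its case $\A=0$ gives Theorem \ref{thm-wp}.

\begin{proposition}\label{prop-wp}
Every measure $\mu(K,\A,\delta)$ of Section \ref{subs-super} is regularizing.
\end{proposition}

The argument has three parts. We derive bounds for the Galerkin approximations, show that the high modes of an arbitrary weak solution are small, and compare that solution with the approximations. Unless stated otherwise, constants $C$ depend only on $K$, $\A$ and $T$. In particular they do not depend on $\delta$.

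\subsection{Galerkin approximation}

By \eqref{adm} we may compensate the sum in \eqref{weak}. Thus \eqref{weak} is equivalent to the family of equations, for $n\ge K$,
\begin{equation}\label{proj}
\begin{aligned}
P_nu(t)=P_nu_0&+\int_0^t\big[-P_nB(u)+\A P_Ku-\gamma(D)P_nu+E_nu\big]\,\d s\\
&+\int_0^t\!\!\int P_nJ_\sigma u(s-)\,\tilde N(\d\sigma,\d s).
\end{aligned}
\end{equation}
For $m\ge K$, the Galerkin approximation $u_m$ is the $H_m$-valued solution of \eqref{proj} with $n=m$. This is a finite dimensional equation with a locally Lipschitz drift and a linear, square integrable jump coefficient. It has a unique local solution. The solution is global, because the proof of \eqref{energy} below applies up to the exit time from any ball. Note that $u_m$ satisfies \eqref{proj} for all $K\le n\le m$. Put
\[
\mathcal E_T(u)=\sup_{t\le T}\|u(t)\|^2+\int_0^T\|u\|_V^2\,\d t,\qquad \vartheta_n=\theta_n+\Lambda_{n+1}^{-1/2}.
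\]
Then $\vartheta_n\le2\delta$ and $\vartheta_n\to0$.

\begin{lemma}\label{lem-energy}
For $K\le n\le m$ and $\rho>0$,
\begin{gather}
\P\big(\mathcal E_T(u_m)>\rho\big)\le C\|u_0\|^2/\rho,\label{energy}\\
\P\Big(\sup_{t\le T}\|P_n^\perp u_m\|>\rho\Big)\le\frac{\|P_n^\perp u_0\|^2+\vartheta_n^{1/2}}{\rho^2}
+\P\Big(C\big(1+\mathcal E_T(u_m)\big)^{3/2}>\vartheta_n^{-1/2}\Big).\label{tail}
\end{gather}
\end{lemma}

\begin{proof}
We have $\<B(u_m),u_m\>=0$ and $\<\gamma(D)u_m,u_m\>=\|u_m\|_V^2-\|u_m\|^2$. By \eqref{mu1}, the drift of $\|u_m\|^2$ is at most
\[
(2\|\A\|+2)\|u_m\|^2-(2-2\delta-\delta^2)\|u_m\|_V^2\le C\|u_m\|^2-\|u_m\|_V^2 .
\]
Lemma \ref{gronwall} with $X_t=\|u_m(t)\|^2+\int_0^t\|u_m\|_V^2\,\d s$ gives \eqref{energy}.

Let $q=P_n^\perp u_m$. Since $q\perp H_K$, the operator $\A$ does not enter the drift of $\|q\|^2$. By \eqref{V}, \eqref{mu1} and \eqref{mu3}, this drift is at most
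\[
2\big(\|B(u_m)\|+\|E_mu_m\|\big)\|q\|+\theta_n\|u_m\|_V^2\le C\vartheta_n(1+\|u_m\|)\|u_m\|_V^2 .
\]
Lemma \ref{gronwall} with $g=0$ and $\eta=\vartheta_n^{1/2}$ gives \eqref{tail}.
\end{proof}

\subsection{Estimates for arbitrary weak solutions}

The next lemma is the reason why uniqueness needs no extra assumption. Its key point is that the bounds \eqref{mu2} involve only the $L^2$ norm and do not depend on $\Lambda_n$.

\begin{lemma}\label{lem-auto}
For every weak solution $u$, we have $M_{n-1}^2\int_0^T\|P_n^\perp u\|^2\,\d t\to0$ in probability as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $R>\|u_0\|$ and $\tau=T\wedge\inf\{t:\|u(t)\|>R\}$. For $j>K$ put $y_j=(P_j-P_{j-1})u$. Then $|\<B(u),y_j\>|\le\|u\|^2\|\nabla y_j\|_{L^\infty}\le Cj^3\|u\|^3$. By \eqref{mu2}, before time $\tau$ the drift of $\|y_j\|^2$ is at most
\[
-2\Lambda_j\|y_j\|^2+Cj^3R^3+3M_{j-1}^2R^2 .
\]
Localizing the martingale and taking expectations, we get
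\[
\E\int_0^\tau\|y_j\|^2\,\d t\le C_R\,j^3M_{j-1}^2/\Lambda_j .
\]
The sequence $M_j$ is nondecreasing, so \eqref{Lambda} yields
\[
M_{n-1}^2\,\E\int_0^\tau\|P_n^\perp u\|^2\,\d t\le C_R\sum_{j>n}j^3\e^{-j^2}\to0 .
\]
Finally $\P(\tau<T)\to0$ as $R\to\infty$, because the paths are locally bounded.
\end{proof}

\begin{lemma}\label{lem-comp}
Let $n>K$. Let $u$ be a weak solution, or a Galerkin approximation of order $m\ge n$, whose datum may differ from that of $u_n$. Then $w=P_nu-u_n$ satisfies
\[
\|w(t)\|^2\le\|w(0)\|^2+C\int_0^t\Big[(1+\|u_n\|_V)\|w\|^2+\big(M_{n-1}^2+\|u\|^2\big)\|P_n^\perp u\|^2\Big]\d s+\mathcal M_t .
\]
\end{lemma}

\begin{proof}
Put $q=P_n^\perp u$, so that $u-u_n=w+q$. By \eqref{proj}, the drift of $\|w\|^2$ is
\[
2\big\<\A P_Kw-\gamma(D)w+E_n(w+q),w\big\>+\int\|P_nJ_\sigma(w+q)\|^2\,\d\mu-2\<B(u)-B(u_n),w\>.
\]
Apply \eqref{mu1} to $w$ and \eqref{mu2} to $q$. Since $2\delta+2\delta^2\le1$, the first two terms together are at most
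\[
C\|w\|^2-\|w\|_V^2+3M_{n-1}^2\|q\|^2 .
\]
For the last term, \eqref{V} gives
\begin{align*}
2|\<B(u)-B(P_nu),w\>|&\le4\|u\|\,\|q\|\,\|\nabla w\|_{L^\infty}\le\|w\|_V^2+C\|u\|^2\|q\|^2,\\
2|\<B(P_nu)-B(u_n),w\>|&=2|\<w\cdot\nabla u_n,w\>|\le C\|u_n\|_V\|w\|^2 .
\end{align*}
Adding the three bounds proves the lemma.
\end{proof}

\subsection{Proof of well-posedness}

\begin{proof}[Proof of Proposition \ref{prop-wp}]
All limits in this proof are in probability. By \eqref{energy}, the variables $\mathcal E_T(u_m)$ and $\int_0^T\|u_m\|_V\,\d t$ are bounded in probability.

\textbf{Step 1. Existence and regularity.} By \eqref{Lambda} and \eqref{V}, for $m\ge n>K$,
\[
\int_0^T\big(M_{n-1}^2+\|u_m\|^2\big)\|P_n^\perp u_m\|^2\,\d t\le\e^{-n^2}\big(1+\mathcal E_T(u_m)\big)^2 .
\]
Lemmas \ref{lem-comp} and \ref{gronwall} show that $\sup_{t\le T}\|P_nu_m-u_n\|\to0$ as $n\to\infty$, uniformly in $m\ge n$. By \eqref{tail}, the same holds for $\sup_{t\le T}\|P_n^\perp u_m\|$. Hence $u_m$ converges, uniformly on bounded time intervals, to an adapted process $u$ with c\`adl\`ag paths in $H$. By Fatou's lemma, \eqref{energy} holds for $u$. Together with \eqref{V}, this gives property (2) of Definition \ref{def-reg}.

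Now fix $n$ and let $m\to\infty$ in equation \eqref{proj} for $u_m$. The drift is Lipschitz on bounded subsets of $H$, so it converges. The stochastic integral converges by \eqref{adm}, \eqref{ito} and Lemma \ref{gronwall}. Thus $u$ is a weak solution.

\textbf{Step 2. Uniqueness.} Let $\tilde u$ be any weak solution with datum $u_0$. By Lemma \ref{lem-auto} and the local boundedness of its paths,
\[
\int_0^T\big(M_{n-1}^2+\|\tilde u\|^2\big)\|P_n^\perp\tilde u\|^2\,\d t\to0 .
\]
Lemmas \ref{lem-comp} and \ref{gronwall} give $\sup_{t\le T}\|P_n\tilde u-u_n\|\to0$. Since $u_n\to u$, we conclude that $\tilde u=u$.

\textbf{Step 3. Dependence on the datum.} Let $\tilde u$ now be the solution with another datum $\tilde u_0$. Apply Lemma \ref{lem-comp} to its Galerkin approximation $\tilde u_n$, for which $P_n^\perp\tilde u_n=0$. Use Lemma \ref{gronwall} and let $n\to\infty$. For all $b,\rho>0$ we obtain
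\[
\P\Big(\sup_{t\le T}\|\tilde u-u\|^2>\rho\Big)\le\frac{\e^b\|\tilde u_0-u_0\|^2}\rho+\sup_n\P\Big(C\int_0^T(1+\|u_n\|_V)\,\d t>b\Big).
\]
Let $\tilde u_0\to u_0$ and then $b\to\infty$. This completes the proof of property (3).
\end{proof}

\section{Scaling limits of stochastic 3D Euler equations}\label{sec-lim}

We first show that, as $\delta\to0$, the solution follows the truncated Euler system with the linear term $\A$:
\begin{equation}\label{lin}
\partial_tv=-P_KB(v)+\A v,\qquad v(0)=P_Ku_0 .
\end{equation}
Its solutions are global and satisfy $\|v(t)\|\le\e^{\|\A\|t}\|u_0\|$. We then show that systems of this form approximate every vector field that vanishes at the origin.

\begin{proposition}\label{prop-lin}
Fix $K$, $\A$ and $R,T,\rho>0$. Let $u$ be the weak solution for the measure $\mu(K,\A,\delta)$, and let $v$ solve \eqref{lin}. Then, as $\delta\to0$ and uniformly in $\|u_0\|\le R$,
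\[
\P\Big(\sup_{t\le T}\|u-v\|>\rho\Big)\le4\rho^{-2}\|P_K^\perp u_0\|^2+o(1).
\]
\end{proposition}

\begin{proof}
Take $n=K$ in \eqref{tail}, use \eqref{energy} and $\vartheta_K\le2\delta$, and let $m\to\infty$. This gives
\[
\P\Big(\sup_{t\le T}\|P_K^\perp u\|>\rho/2\Big)\le4\rho^{-2}\|P_K^\perp u_0\|^2+o(1).
\]
By \eqref{proj}, $P_Ku$ satisfies the integral form of \eqref{lin} up to the error
\[
\int_0^t\big[P_KB(P_Ku)-P_KB(u)+E_Ku\big]\,\d s+\int_0^t\!\!\int P_KJ_\sigma u(s-)\,\tilde N(\d\sigma,\d s).
\]
Since $\|P_K^\perp u\|\le\delta\|u\|_V$, the first integrand has norm at most $C\delta(1+\|u\|)\|u\|_V$. The squared norm of the stochastic integral has drift at most $\delta^2\|u\|_V^2$. Moreover, $\mathcal E_T(u)$ is bounded in probability, uniformly in $\delta$ and in $\|u_0\|\le R$. By Lemma \ref{gronwall}, the error tends to zero in probability, uniformly on $[0,T]$ and in $u_0$. The vector field in \eqref{lin} is locally Lipschitz, so Gronwall's inequality gives the same conclusion for $P_Ku-v$.
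\end{proof}

The next result is deterministic.

\begin{proposition}\label{prop-ode}
Let $F:H_n\to H_n$ be locally Lipschitz with $F(0)=0$. Let $R,T\ge1$ and $\eps\in(0,1]$. There are $K\ge n$ and a linear map $\A:H_K\to H_K$ with the following property. Suppose that $\|u_0\|\le R$, $T'\le T$, and that the solution of $\partial_t\bar v=F(\bar v)$, $\bar v(0)=P_nu_0$, satisfies $\|\bar v\|\le R$ on $[0,T']$. Then the solution $v$ of \eqref{lin} satisfies
\[
\sup_{t\le T'}\|v-\bar v\|\le2\|P_n^\perp u_0\|+3\eps .
\]
\end{proposition}

\begin{proof}
All estimates are on $[0,T']$. No choice below depends on $u_0$ or $T'$.

\textbf{Step 1. Reduction to a quadratic field.} Let $\tilde F$ be a polynomial map of degree at most $q$, with $q\ge2$ and $\tilde F(0)=0$, such that $\|\tilde F-F\|\le\eps'$ on the ball of radius $R+1$. For $z\in H_n$ write $\bar z=z/(2R+2)$. There are linear maps $S_j:H_n^{\otimes j}\to H_n$ with $\tilde F(z)=\sum_{j=1}^qS_j(\eps\bar z^{\otimes j})$. Introduce new variables $y=(y_2,\dots,y_q)$ with $y_j\in H_n^{\otimes j}$, and put $y_1=\eps\bar z$. Consider the quadratic system
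\begin{equation}\label{quad}
\dot z=\sum_{j=1}^qS_jy_j,\qquad \dot y_j=\lambda\,(y_{j-1}\otimes\bar z-y_j),\quad2\le j\le q,
\end{equation}
with $z(0)=P_nu_0$ and $|y(0)|\le R$.

As long as $\|z\|\le R+1$, we have $\|\bar z\|\le1/2$, and hence $\frac{\d}{\d t}|y|^2\le\lambda|y|(\eps-|y|)$. Therefore
\begin{equation}\label{ybound}
|y(t)|\le\max\{|y(0)|,\eps\},
\end{equation}
and $\dot z$ is bounded independently of $\lambda$. The errors $r_j=y_j-\eps\bar z^{\otimes j}$ satisfy $r_1=0$ and
\[
\dot r_j=-\lambda r_j+\lambda\,r_{j-1}\otimes\bar z+O(1).
\]
By induction on $j$, $\int|r_j|\,\d t=O(1/\lambda)$. Thus $\int\|\dot z-F(z)\|\,\d t\le T\eps'+O(1/\lambda)$. Choose $\eps'$ small in terms of $\eps$, $T$ and the Lipschitz constant of $F$ on the ball, and then choose $\lambda$ large. Gronwall's inequality gives $\|z-\bar v\|\le\eps/2$. In particular $z$ does not leave the ball.

Choose $n_1$ so large that the $y$-space embeds isometrically in the orthogonal complement of $H_n$ in $H_{n_1}$. Keep the remaining coordinates constant in time. Then \eqref{quad} defines a vector field $f=f_1+f_2$ on $H_{n_1}$, with $f_1$ linear and $f_2$ homogeneous quadratic. By \eqref{ybound}, its trajectory $v_1$ from $P_{n_1}u_0$ satisfies
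\begin{equation}\label{v1}
\|v_1-\bar v\|\le\|P_n^\perp u_0\|+2\eps,\qquad\|v_1\|\le2R+2 .
\end{equation}

\textbf{Step 2. Computing $f_2$ with the Euler nonlinearity.} Let $z_1,\dots,z_d$ be orthonormal coordinates on $H_{n_1}$, and write
\[
f_2(z)+P_{n_1}B(z)=\sum_{i,j}z_iz_j\,g_{ij},\qquad g_{ij}\in H_{n_1}.
\]
Let $\alpha\in(0,1)$. Take distinct integers $m_1,\dots,m_d>2n_1$ and put $K=\max_im_i$. With $e_1,e_2,e_3$ the coordinate vectors, set $\chi_{ij}=e_3\sin(m_ix_1)\cos(m_jx_2)$. These fields lie in $H_K$ and are mutually orthogonal. Define $\mathcal I:H_{n_1}\to H_K$ and $\mathcal R:H_K\to H_{n_1}$ by
\[
\mathcal Iz=z+\alpha\sum_iz_i\big(e_2\sin m_ix_1+e_3\sin m_ix_2\big),\qquad
\mathcal Rv=P_{n_1}v-\sum_{i,j}\frac{\<v,\chi_{ij}\>}{\alpha^2m_j\|\chi_{ij}\|^2}\,g_{ij}.
\]
Then $\mathcal R\mathcal I=\Id$ and $\|\mathcal Iz-z\|=\alpha\|z\|$. Taking all $m_i$ large, we also have $\|\mathcal R-P_{n_1}\|\le\alpha$.

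The field $z'=\mathcal Iz-z$ satisfies $z'\cdot\nabla z'=\alpha^2\sum_{i,j}z_iz_jm_j\chi_{ij}$. In each frequency $k$ of the cross terms $z\cdot\nabla z'+z'\cdot\nabla z$, exactly one of $|k_1|,|k_2|$ exceeds $n_1$. So these terms are orthogonal to $H_{n_1}$ and to every $\chi_{ij}$. Also $B(z)\in H_{2n_1}$ is orthogonal to every $\chi_{ij}$. Hence
\begin{equation}\label{gate}
-\mathcal RP_KB(\mathcal Iz)=-P_{n_1}B(z)+\sum_{i,j}z_iz_j\,g_{ij}=f_2(z).
\end{equation}

\textbf{Step 3. The linear operator.} For $\lambda'>0$ put
\[
\A=\mathcal If_1\mathcal R-\lambda'(\Id-\mathcal I\mathcal R).
\]
Let $v$ solve \eqref{lin}, and set $z=\mathcal Rv$ and $h=v-\mathcal Iz$. Then
\[
\dot z=f_1z-\mathcal RP_KB(\mathcal Iz+h),\qquad \dot h=-\lambda'h-(\Id-\mathcal I\mathcal R)P_KB(\mathcal Iz+h).
\]
Initially, $\|z(0)-v_1(0)\|\le\alpha R$ and $\|h(0)\|\le\|P_n^\perp u_0\|+3\alpha R$. As long as $\|z\|\le2R+3$ and $\|h\|\le4R+1$, these equations and \eqref{gate} give
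\[
\|h(t)\|\le\e^{-\lambda't}\|h(0)\|+O(1/\lambda'),\qquad \int\|\dot z-f(z)\|\,\d t=O(1/\lambda').
\]
Let $c_f$ be the Lipschitz constant of $f$ on the ball of radius $2R+3$; it does not depend on $\alpha$. Gronwall's inequality yields $\|z-v_1\|\le\e^{c_fT}\alpha R+O(1/\lambda')$.

Choose $\alpha$ small, then the $m_i$, and then $\lambda'$ large. The two assumed bounds are then never attained, and
\[
\|v-v_1\|\le\|h\|+\|\mathcal Iz-z\|+\|z-v_1\|\le\|P_n^\perp u_0\|+\eps .
\]
Together with \eqref{v1}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-univ}]
Apply Proposition \ref{prop-ode} to $F_n$, with $R=T=n$ and $\eps=1/n$. This gives $K_n\ge n$ and $\A_n$. Next choose $\delta_n\le1/(4n)$ so small that the $o(1)$ term in Proposition \ref{prop-lin}, for $K_n$, $\A_n$ and $R=T=n$, is at most $1/n$ for each $\rho\in\{1,\frac12,\dots,\frac1n\}$. Put $\mu^n=\mu(K_n,\A_n,\delta_n)$. These measures are regularizing by Proposition \ref{prop-wp}, and $\var(\mu^n)\le\delta_n\to0$.

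Let $u_0$ and $T$ be as in the theorem, and fix an integer $j\ge1$. For large $n$ we have $n\ge j$, $n\ge T$, $n\ge\|u_0\|$ and $n\ge\sup_{t\le T}\|v^n\|$. The two propositions then give
\[
\P\Big(\sup_{t\le T}\|u^n-v^n\|>\frac1j+2\|P_n^\perp u_0\|+\frac3n\Big)\le4j^2\|P_n^\perp u_0\|^2+\frac1n .
\]
Since $\|P_n^\perp u_0\|\to0$ and $j$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $F_n$ be the Galerkin truncation of the equation in question, with $F_n=0$ in (d). In every case $\<F_n(v),v\>\le0$. So $\|v^n\|\le\|u_0\|$, and Theorem \ref{thm-univ} applies to all $u_0$ and $T$. It remains to identify the limits of the deterministic sequence $v^n$.

In (a), the classical compactness argument shows that every subsequence of $v^n$ has a further subsequence converging in $L^2(0,T;H)$ to a weak solution that satisfies the energy inequality \cite[Chapter 1]{Lions}. In (b), the stress is monotone with growth exponent $p=3\ge5/2$. For such exponents the weak solution in $L^\infty(0,T;H)\cap L^p(0,T;W^{1,p})$ is unique, and the Galerkin approximations converge to it in $L^2(0,T;H)$; see \cite[Chapter 2]{Lions} and \cite[Chapter 5]{MNRR}. In (c), we have
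\[
\frac{\d}{\d t}\|v^n-P_nv\|\le\|\nabla P_nv\|_{L^\infty}\|v^n-P_nv\|+\|B(P_nv)-B(v)\|,
\]
and $P_nv\to v$ in $C([0,T];H^3)$, so Gronwall's inequality applies. In (d), $v^n=P_nu_0$.
\end{proof}

\appendix

\section{Two averages}

\begin{lemma}\label{lem-loop}
For the loop \eqref{loop}, the numbers \eqref{cij} with $i,j\ge1$ and $i+j\le r+2$ vanish, except for $c_{r2}=2^{-r}/(r-1)!$.
\end{lemma}

\begin{proof}
The function $X_1^i$ is a cosine polynomial with even frequencies at most $2i$. So only the sine terms of $X_2^j$ with such frequencies contribute to $c_{ij}$. If $j$ is odd, all frequencies of $X_2^j$ are odd, and $c_{ij}=0$.

If $j$ is even, the sine part of $X_2^j$ is a combination of the functions $\cos^{j-l}\theta\,\sin^l(2r+1)\theta$ with $l$ odd. Their frequencies are at least $(2r+1)-(j-1)$. Thus $c_{ij}\ne0$ requires $2i\ge2r+2-j$, that is, $i+j\ge r+1+j/2$. Together with $i+j\le r+2$, this forces $(i,j)=(r,2)$.

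The sine part of $X_2^2$ is $\sin2r\theta+\sin(2r+2)\theta$, and the mean of $\cos^r2\theta\,\cos2r\theta$ is $2^{-r}$. Hence $c_{r2}=2r\cdot2^{-r}/(2\,r!)$.
\end{proof}

\begin{lemma}\label{lem-avg}
Identity \eqref{avg} holds on $H\cap C^\infty$.
\end{lemma}

\begin{proof}
Write $\nu=\nabla I$, $W=e\times\nu$ and $\zeta=\curl\partial_e^{r-1}\psi$. Then
\[
\nu\,\partial_W(\nu\cdot\zeta)=(\nu\otimes\nu)\,\partial_W\zeta+(\nu\otimes\partial_W\nu)\,\zeta .
\]
Averaging over translations replaces each coefficient by its spatial mean. The coefficients of the first term are odd functions of $x$, so their means vanish.

With $\theta_j=k_j\cdot x$, the coefficient of the second term is
\[
\nu\otimes\partial_W\nu=-\sum_{i,j,l}e\cdot(k_j\times k_l)\,\sin\theta_i\sin\theta_j\cos\theta_l\;k_i\otimes k_l .
\]
Any two of the three angles are independent and uniform, and $\theta_1+\theta_2+\theta_3=0$. So the trigonometric factor has mean $-1/4$ if $i,j,l$ are distinct, and mean zero otherwise. Moreover $k_1\times k_2=k_2\times k_3=k_3\times k_1=e$. The mean of $\nu\otimes\partial_W\nu$ is therefore
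\[
\frac{|e|^2}4\sum_{i\in\Z/3\Z}\big(k_{i+1}\otimes k_i-k_i\otimes k_{i+1}\big).
\]
Each summand maps $\zeta$ to $(k_i\times k_{i+1})\times\zeta=e\times\zeta$. Hence the averaged operator sends $\psi$ to $-\Pi[e\times\zeta]$. Since $e\times\curl\phi=\nabla(e\cdot\phi)-\partial_e\phi$, this equals $\partial_e^r\psi$.
\end{proof}

\end{document}
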